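\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\mn}{\medskip\noindent}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\FF}{\mathbb{F}_2}

\begin{document}

\title{Linear-time decoding of expander codes\\ down to the distance threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An expander code has linear minimum distance as soon as the expansion ratio $\delta$ of its graph exceeds $1/2$. We show that the same condition allows a constant fraction of errors to be corrected in linear time. More generally, for Tanner codes with local distance $d_0$, the necessary condition $\delta d_0>1$ is also sufficient, which answers a question of Cheng, Ouyang, Shangguan and Shen. The proof adapts the level-set argument by which Devlin and Kahn obtain perfect fractional matchings from expansion. We also determine how the worst-case radius of linear programming decoding depends on the check degree, and give a linear-time decoder for quantum expander codes with $\delta>1/2$.
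\end{abstract}

\section{Introduction}

Codes defined by sparse graphs, which go back to Gallager \cite{Gal} and Tanner \cite{Tan}, owe much of their importance to the fact that one property of the graph, expansion, gives both large distance and fast decoding. The two conclusions have, however, required different amounts of expansion.

Let $G$ be a bipartite graph with a set $V$ of $n$ \emph{variables}, each of degree $c$, and a set $U$ of \emph{checks}, each of degree between $1$ and $d$. For $\alpha,\delta\in(0,1)$, we call $G$ an $(\alpha,\delta)$-\emph{expander} if
\[
|N(X)|\ge \delta c|X|\qquad\text{for all $X\subseteq V$ with $|X|\le \alpha n$,}
\]
where $N(X)$ is the set of neighbors of $X$.

\begin{quote}
\textbf{Tanner codes.} Fix a finite alphabet $\Sigma$ and, for each check $u$, a nonempty $C_u\subseteq\Sigma^{N(u)}$, any two members of which differ in at least $d_0$ places. The associated \emph{Tanner code with local distance $d_0$} consists of the $w\in\Sigma^V$ with $w|_{N(u)}\in C_u$ for every $u$. When $\Sigma=\FF$ and each $C_u$ is the set of words of even weight (so $d_0=2$), this is the \emph{expander code} of $G$.
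\end{quote}

If two codewords differ exactly on $X$, then every check in $N(X)$ has at least $d_0$ neighbors in $X$. So the minimum distance exceeds $\alpha n$ provided
\begin{equation}\label{threshold}
\delta d_0>1.
\end{equation}
Without \eqref{threshold} the distance can be bounded, since the graph may then contain $d_0$ variables with identical neighborhoods. (See \cite{Vid,COSS} for biregular examples.) The natural question is whether \eqref{threshold} also suffices for efficient correction of $\Omega(n)$ errors.

\mn
For expander codes, \eqref{threshold} reads $\delta>1/2$. Sipser and Spielman \cite{SS} gave a linear-time decoder for $\delta>3/4$. Feldman, Malkin, Servedio, Stein and Wainwright \cite{FMSSW} showed that the polynomial-time linear programming (LP) decoder of \cite{FWK} succeeds for $\delta>2/3+1/(3c)$. Viderman lowered this to $2/3$ \cite{VidLP}, and found a linear-time algorithm for $\delta>2/3-1/(6c)$ \cite{Vid}. (For larger radii under stronger expansion see \cite{CCLO}.)

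For general Tanner codes, Dowling and Gao \cite{DG} obtained linear-time decoding when $d_0=\Omega(c\delta^{-2})$. Cheng, Ouyang, Shangguan and Shen \cite{COSS} asked for the exact condition on $\delta$ and $d_0$, and proved that $\delta d_0>3$ is enough. Zhou and Guo \cite{ZG} improved this to $\delta d_0>2$. These are the best bounds we know of. Our main result closes the gap in both settings. To state it, set
\[
\rho=\frac{(d_0-1)\delta}{1-\delta}\qquad\text{and}\qquad \ell=\left\lfloor\frac{\log 2}{\log\rho}\right\rfloor,
\]
noting that \eqref{threshold} is equivalent to $\rho>1$.

\begin{theorem}\label{main}
If $\delta d_0>1$, then there is a $b=b(\delta,d_0)>0$ such that every Tanner code with local distance $d_0$ on an $(\alpha,\delta)$-expander can be decoded from any $b\alpha d^{-\ell}n$ errors in deterministic time $O(n)$. The decoder can also be run in $O(\log n)$ parallel steps, passing messages of bounded size along the edges of $G$.
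\end{theorem}

\begin{theorem}\label{LP}
{\rm (a)} Under the hypotheses of Theorem~\ref{main}, the LP decoder corrects any $b\alpha d^{-\ell}n$ errors.

\noindent
{\rm (b)} Let $d_0=2$ and $\delta\in(1/2,2/3)$, with $\rho^\ell\neq 2$. There are $c$ and $\alpha$, depending only on $\delta$, such that for each $d>8c$ there are arbitrarily large $(\alpha,\delta)$-expanders whose expander codes have rate at least $1/2$ and on which the LP decoder fails for some set of at most $2(d-1)^{-\ell}n$ errors.
\end{theorem}

For expander codes, $\ell$ is $0$ when $\delta>2/3$, is $1$ when $2-\sqrt2<\delta\le 2/3$, and tends to infinity as $\delta\downarrow1/2$. Thus Theorem~\ref{LP} explains the $2/3$ of \cite{FMSSW,VidLP}: it is the point below which the LP radius must depend on $d$. Part (a) applies, for example, to random $(3,d)$-biregular graphs, whose small sets expand by any fixed ratio less than $2/3$ \cite[Ch.~8]{RU}.

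We have not tried to optimize $b$, and do not claim better radii where the earlier results apply. The graphs in (b) have checks of several degrees, and we do not know whether some other efficient decoder can avoid the factor $d^{-\ell}$.

\mn
The best known Tanner codes are those whose variables and checks are the edges and vertices of a $d$-regular graph with second largest eigenvalue at most $\lambda$, where $\lambda\ge0$. The standard eigenvalue bound gives linear distance when $d_0>\lambda$ \cite{SS}, while the decoders of Z\'emor \cite{Zem} and of Skachek and Roth \cite{SR} are analyzed under hypotheses at least as strong as $d_0>2\lambda$.

\begin{corollary}\label{spectral}
For fixed $d\ge d_0>\max\{\lambda,1\}$, these codes can be decoded from $\Omega(n)$ errors in time $O(n)$.
\end{corollary}

Our starting point is an argument of Devlin and Kahn \cite{DK}. To show that an expansive hypergraph has a perfect fractional matching and a unique optimal fractional cover, they apply the expansion hypothesis to every level set of a competing cover and integrate. This turns a statement about sets into one about weightings with no loss in the constant. We do the same with the distance argument that gave \eqref{threshold}.

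For $\omega:V\to[0,\infty)$, let $M(s)$ be the sum of the $s$ largest values of $\omega$ (all of them if $s\ge n$), and define $r\in\mathbb{R}^U$ by
\[
r_u=\Big(d_0\max_{v\in N(u)}\omega_v-\sum_{v\in N(u)}\omega_v\Big)^{+}.
\]
So $r=0$ if $\omega$ is the indicator of the set on which two codewords differ.

\begin{proposition}\label{levels}
Let $G$ be an $(\alpha,\delta)$-expander with $\delta d_0>1$, and let $D=\lceil d/(1-\delta)\rceil$. Then for any $\omega:V\to[0,\infty)$ and positive integer $s<\alpha n/2$,
\[
M(s)\le \frac{M(Ds)}{\rho\,(1-2s/(\alpha n))}+2\sqrt{s}\,\|r\|_2 .
\]
\end{proposition}

\noindent
Decoding requires that the error set carry less than half the weight. One application of Proposition~\ref{levels} gives this when $\rho>2$. Since the gain is realized within a bounded factor of $s$, the proposition can be iterated, and then any $\rho>1$ will do.

A similar count of collisions appears in the work of Berinde \emph{et al.} \cite{BGIKS} on sparse recovery, and iteration over scales is used by Guruswami, Lee and Razborov \cite{GLR} to construct Euclidean sections. Earlier bounds on fractional codewords of Tanner codes are in \cite{KS}. Linear-time approximation of the LP decoder was studied by Burshtein \cite{Bur}, and our iteration is related to the projection methods of \cite{BLDR,YWD}.

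\mn
Our last result concerns the quantum expander codes of Leverrier, Tillich and Z\'emor \cite{LTZ} (see Section~\ref{secQuantum} for definitions). Such a code, of length $N$, has distance $\Omega(\sqrt N)$ when $\delta>1/2$, while the linear-time decoder of \cite{LTZ} assumes $\delta>5/6$.

\begin{theorem}\label{quantum}
Suppose $G$ is biregular and is an $(\alpha,\delta)$-expander from both sides, with $\delta>1/2$. Then its quantum expander code can be decoded from $\Omega(\sqrt N)$ errors in deterministic time $O(N)$, using $O(N)$ bits that are precomputed from $G$ in polynomial time.
\end{theorem}

\mn
\textbf{Outline.}
Section~\ref{secPrelim} describes the LP decoder and recalls a fact about gradient descent. Proposition~\ref{levels} and Theorem~\ref{LP} are proved in Section~\ref{secLevels}. Section~\ref{secLinear} gives the linear-time decoder, proving Theorem~\ref{main} and Corollary~\ref{spectral}, and Section~\ref{secQuantum} derives Theorem~\ref{quantum}.

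\section{Preliminaries}\label{secPrelim}

The parameters $c,d,d_0,\alpha,\delta$ and $\Sigma$ are fixed, and implied constants may depend on them. Running times refer, as usual in this subject, to a unit-cost RAM. We write $\|\cdot\|$ and $\dist$ for Euclidean norm and distance, $\omega(X)=\sum_{v\in X}\omega_v$, and $|\omega|=\omega(V)$. A word $y\in\Sigma^V$ \emph{violates} $u$ if $y|_{N(u)}\notin C_u$, and otherwise \emph{satisfies} it.

\mn
Let $\Delta\subseteq\mathbb{R}^\Sigma$ be the simplex of probability vectors. We identify symbols with the vertices of $\Delta$, and so regard words as points of $Q:=\Delta^V$. Let $P_u\subseteq\Delta^{N(u)}$ be the convex hull of $C_u$, and call $x\in Q$ \emph{feasible} if $x|_{N(u)}\in P_u$ for all $u$. Given a received word $y$, the \emph{LP decoder} minimizes
\[
\cost(x)=\sum_{v\in V}\big(1-x_v(y_v)\big)
\]
over feasible $x$. It succeeds if the transmitted word is the unique minimizer.

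For words $w,y$ and $x\in Q$ we will always take
\[
F=\{v:y_v\ne w_v\}\qquad\text{and}\qquad \omega_v=1-x_v(w_v),
\]
with $r$ defined from $\omega$ as above. The $v$th term of $\cost(x)$ equals $\omega_v$ if $v\notin F$ and is at least $1-\omega_v$ if $v\in F$. Thus
\begin{equation}\label{cost}
\cost(x)\ge |F|+|\omega|-2\omega(F),
\end{equation}
with equality when $|\Sigma|=2$.

\begin{lemma}\label{local}
If $w$ satisfies $u$, then $r_u\le d_0\sqrt d\,\dist(x|_{N(u)},P_u)$.
\end{lemma}

\begin{proof}
Let $z$ be the point of $P_u$ nearest $x|_{N(u)}$, and set $\omega'_v=1-z_v(w_v)$. Then $z$ is the mean of a random member of $C_u$, which differs from $w$ at $v$ with probability $\omega'_v$. If this random word differs from $w|_{N(u)}$ at all, it does so in at least $d_0$ places. Hence $d_0\omega'_v-\sum_{v'\in N(u)}\omega'_{v'}\le0$ for each $v\in N(u)$. The coefficients of this linear form have absolute value at most $d_0$, so $r_u\le d_0\sum_{v\in N(u)}|\omega_v-\omega'_v|$, and Cauchy--Schwarz finishes the proof.
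\end{proof}

The next fact is standard (see, e.g., \cite{BT}). We include the argument because we will use it with a $z$ that need not minimize $f$.

\begin{lemma}\label{descent}
Let $f$ be a convex function on $\mathbb{R}^{V\times\Sigma}$ with $(1/\tau)$-Lipschitz gradient. Let $x^0\in Q$, and let $x^{i+1}$ be the point of $Q$ nearest $x^i-\tau\nabla f(x^i)$. Then for all $z\in Q$ and $k\ge1$,
\[
f(x^k)\le f(z)+\|x^0-z\|^2/(2\tau k).
\]
\end{lemma}

\begin{proof}
The point $x^{i+1}$ minimizes over $Q$ the quadratic
\[
q(z)=f(x^i)+\langle\nabla f(x^i),z-x^i\rangle+\|z-x^i\|^2/(2\tau),
\]
which satisfies $f(z)\le q(z)\le f(z)+\|z-x^i\|^2/(2\tau)$. So for $z\in Q$,
\[
f(x^{i+1})\le q(x^{i+1})\le q(z)-\frac{\|z-x^{i+1}\|^2}{2\tau}
\le f(z)+\frac{\|z-x^i\|^2-\|z-x^{i+1}\|^2}{2\tau}.
\]
Taking $z=x^i$ shows that $f(x^i)$ is nonincreasing in $i$. Summing over $i<k$ for fixed $z$ then gives the lemma.
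\end{proof}

\section{Proofs of Proposition~\ref{levels} and Theorem~\ref{LP}}\label{secLevels}

\begin{proof}[Proof of Proposition~\ref{levels}]
Let $a=\lfloor\alpha n\rfloor$. Since $\alpha n>2$, we have $a>\alpha n/2>s$. Let $S$ be a set of $s$ variables with largest weights, and for $t\ge0$ let
\[
X_t=\{v\in V:\omega_v>t\}.
\]
Each $X_t$ either contains or is contained in $S$, and for any positive integer $j$,
\begin{equation}\label{cake}
M(j)=\int_0^\infty\min\{|X_t|,j\}\,dt.
\end{equation}
For $X\subseteq V$, count the collisions of $X$ at the neighbors of $S$ by
\[
\psi(X)=\sum_{u\in N(S)}\big(|N(u)\cap X|-1\big)^+.
\]
We claim that each level set $X=X_t$ satisfies
\begin{equation}\label{collide}
\psi(X)\le\frac{(1-\delta)c}{1-s/a}\,\min\{|X|,Ds\}.
\end{equation}
The bound involving $Ds$ holds because $\psi(X)\le d|N(S)|\le cds\le(1-\delta)cDs$. For the bound involving $|X|$, note first that expansion gives
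\begin{equation}\label{small}
\psi(Y)\le c|Y|-|N(Y)|\le(1-\delta)c|Y|\qquad\text{whenever }|Y|\le a.
\end{equation}
So we may assume $|X|>a$. Then $X\supseteq S$, and for any $Y\supseteq S$,
\[
\psi(Y)=\psi(S)+\sum_{v\in Y\setminus S}|N(v)\cap N(S)|.
\]
Let $Y$ consist of $S$ and the $a-s$ members of $X\setminus S$ for which $|N(v)\cap N(S)|$ is largest. Then, using \eqref{small},
\[
\psi(X)\le\frac{|X|-s}{a-s}\,\psi(Y)\le\frac{|X|}{a-s}\,(1-\delta)ca,
\]
which completes the proof of \eqref{collide}.

\mn
Now write $m_u$ and $\sigma_u$ for the maximum and the sum of $\omega$ over $N(u)$. Then
\[
m_u=\int_0^\infty \mathbf{1}_{\{u\in N(X_t)\}}\,dt,\qquad
\sigma_u-m_u=\int_0^\infty\big(|N(u)\cap X_t|-1\big)^+dt.
\]
Expansion of the sets $X_t\cap S$, with \eqref{cake}, gives
\[
\sum_{u\in N(S)}m_u\ \ge\ \int_0^\infty|N(X_t\cap S)|\,dt\ \ge\ \delta c\,M(s),
\]
while \eqref{collide} and \eqref{cake} give
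\[
\sum_{u\in N(S)}(\sigma_u-m_u)\ =\ \int_0^\infty\psi(X_t)\,dt\ \le\ \frac{(1-\delta)c}{1-s/a}\,M(Ds).
\]
Since $(d_0-1)m_u\le(\sigma_u-m_u)+r_u$ and $|N(S)|\le cs$, it follows that
\[
(d_0-1)\delta c\,M(s)\le\frac{(1-\delta)c}{1-s/a}\,M(Ds)+\sqrt{cs}\,\|r\|.
\]
To finish, divide by $(d_0-1)\delta c$, and use $s/a\le 2s/(\alpha n)$ and $(d_0-1)\delta>(d_0-1)/d_0\ge1/2$.
\end{proof}

We can now specify the radius. Since $\rho^{\ell+1}>2$, there is an $\eta=\eta(\delta,d_0)\in(0,1/2)$ for which
\[
\theta:=\big(\rho(1-2\eta)\big)^{-(\ell+1)}<1/2.
\]
Set
\[
b=\eta\big((1-\delta)/2\big)^\ell,\qquad \gamma=b\alpha d^{-\ell},\qquad K=2(\ell+1)D^{\ell/2}.
\]

\begin{lemma}\label{sharp}
For any words $w,y$, any $x\in Q$, and any integer $s$ with $|F|\le s\le\gamma n$,
\[
(1-2\theta)|\omega|\le\cost(x)-|F|+2K\sqrt s\,\|r\|.
\]
\end{lemma}

\begin{proof}
By \eqref{cost} it is enough to show $\omega(F)\le\theta|\omega|+K\sqrt s\,\|r\|$, and we may assume $s\ge1$. Since $D\le2d/(1-\delta)$, we have $D^\ell s\le\eta\alpha n$. So Proposition~\ref{levels} gives, for $0\le i\le\ell$,
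\[
M(D^is)\le\frac{M(D^{i+1}s)}{\rho(1-2\eta)}+2D^{\ell/2}\sqrt s\,\|r\|.
\]
As $\rho(1-2\eta)>1$, these inequalities combine to give
\[
\omega(F)\le M(s)\le\theta M(D^{\ell+1}s)+K\sqrt s\,\|r\|\le\theta|\omega|+K\sqrt s\,\|r\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LP}]
For (a), let $w$ be the transmitted codeword and suppose $|F|\le\gamma n$. If $x$ is feasible, then $r=0$ by Lemma~\ref{local}. Lemma~\ref{sharp} then gives $\cost(x)\ge\cost(w)+(1-2\theta)|\omega|$, and $|\omega|>0$ unless $x=w$.

\mn
For (b), we have $\ell\ge1$ and $\rho^\ell<2$. Choose a rational $\mu=p/q>\rho$ with $\mu^\ell<2$, and put $c=p+q$. Since $\rho=\delta/(1-\delta)$, we have $p>\delta c$, and after multiplying $p$ and $q$ by a large integer we may assume $p-1>\delta c$. Since $\mu>1$ and $\mu^{-\ell}>1/2$, we may also fix $h\ge\ell$ with
\begin{equation}\label{half}
\frac{\mu^{h-\ell+1}-1}{\mu^{h+1}-1}>\frac12.
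\end{equation}

Given $d>8c$, let $V$ be the disjoint union of $V_0,\dots,V_h$, where $|V_0|$ is a large multiple of $4q^h$ and $|V_{i+1}|=\mu(d-1)|V_i|$. There are three kinds of checks.
\begin{itemize}
\item[(i)] The variables of $V_0$ are split into pairs, and each pair shares $q$ checks of degree $2$.
\item[(ii)] For $i<h$, each $v\in V_i$ \emph{owns} $p$ checks. Each of these is adjacent to $v$ and to $d-1$ variables of $V_{i+1}$. The latter are assigned cyclically, so that every variable of $V_{i+1}$ is used $q$ times.
\item[(iii)] On $V_h$ we place a $(p,4p)$-biregular graph in which every $X\subseteq V_h$ of size at most $\alpha_0|V_h|$ has at least $\delta c|X|$ neighbors. Since $\delta c<p-1$, a random such graph has this property for a suitable $\alpha_0=\alpha_0(\delta)>0$ and all large $|V_h|$ \cite[Ch.~8]{RU}.
\end{itemize}
All variables have degree $c$, and all checks have degree between $2$ and $d$. Also $n-|V_h|\le2n/(d-1)\le n/(4c)$. So the number of checks is at most $|V_h|/4+c(n-|V_h|)\le n/2$, and the rate is at least $1/2$. If $|X|\le\alpha_0n/2$, then the members of $X\setminus V_h$ own $p|X\setminus V_h|$ checks, and $X\cap V_h$ has at least $\delta c|X\cap V_h|$ neighbors of kind (iii). Thus we have an $(\alpha_0/2,\delta)$-expander.

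Take $w=0$, and define $x$ by $\omega_v=x_v(1)=d^{-1}(d-1)^{-i}$ for $v\in V_i$. To see that $x$ is feasible, we exhibit at each check a random even subset of its neighbors with the right marginals. At a check owned by $v$, with probability $\omega_v$ take $v$ together with a uniformly chosen one of the other $d-1$ neighbors. At any other check, of degree $j$ say, $\omega$ has a constant value $\beta\le1/d$, and with probability $j\beta/2$ we take a uniformly chosen pair. In both cases the remaining probability goes to the empty set.

Finally, let the error set be $F=V_0\cup\dots\cup V_{h-\ell}$, so that $|F|\le2|V_{h-\ell}|\le2(d-1)^{-\ell}n$. Since $\omega(V_i)=\mu^i\omega(V_0)$, \eqref{half} says that $\omega(F)>|\omega|/2$. Equality in \eqref{cost} now gives $\cost(x)<|F|=\cost(w)$, so the decoder fails.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secLinear}

Fix $\tau$, the reciprocal of a positive integer, small enough that
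\begin{equation}\label{tau}
2\tau+2Kd_0\sqrt{7cd\tau}\le(1-2\theta)/4,
\end{equation}
and set $k=\tau^{-2}$. The decoder repeats the following until the current word violates no check.

\begin{quote}
\textbf{One round.} Given the current word $y$, set $x=y$ and perform $k$ steps, in each of which:
\begin{itemize}
\item every check $u$ computes the point $z^u$ of $P_u$ nearest $x|_{N(u)}$; and then
\item every variable $v$ replaces $x_v$ by the point of $\Delta$ nearest
\[
\frac1c\sum_{u\in N(v)}z^u_v+\tau y_v.
\]
\end{itemize}
Return the word $y'$ in which $y'_v$ is a symbol of largest probability under $x_v$, ties being broken by a fixed order on $\Sigma$.
\end{quote}

\mn
\textbf{Preview.}
The steps of a round are gradient descent for the LP objective, with the constraints replaced by quadratic penalties. The error term in Lemma~\ref{descent} depends on the distance from $y$ to the transmitted word and not on $n$, so a bounded number of steps gives accuracy proportional to $|F|$. The resulting $x$ is nearly feasible only in the Euclidean sense, but this is all that Lemma~\ref{sharp} asks for. It costs nothing to let the target word violate a few checks, so we allow this.

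\begin{lemma}\label{round}
Let $s\le\gamma n$ be a nonnegative integer. Suppose the word $w$ violates at most $\tau^2s/d$ checks and $y$ differs from $w$ in at most $s$ places. Then $y'$ differs from $w$ in at most $s/2$ places.
\end{lemma}

\begin{proof}
Consider the convex function
\[
f(x)=\cost(x)+\frac1{2c\tau}\sum_{u\in U}\dist(x|_{N(u)},P_u)^2
\]
on $\mathbb{R}^{V\times\Sigma}$. The gradient of $\frac12\dist(\cdot,P_u)^2$ at $x|_{N(u)}$ is $x|_{N(u)}-z^u$, and is $1$-Lipschitz. Since each variable lies in $c$ checks, $\nabla f$ is $(1/\tau)$-Lipschitz, and
\[
(x-\tau\nabla f(x))_v=x_v+\tau y_v-\frac1c\sum_{u\in N(v)}(x_v-z^u_v)=\frac1c\sum_{u\in N(v)}z^u_v+\tau y_v.
\]
Projection onto $Q$ acts separately at each variable, so the steps of a round are those of Lemma~\ref{descent}, with $x^0=y$.

From now on let $x=x^k$. Each check violated by $w$ contributes at most $2d/(2c\tau)\le d/\tau$ to $f(w)$, so $f(w)\le|F|+\tau s$. Since $\|y-w\|^2=2|F|\le 2s$, Lemma~\ref{descent} gives $f(x)\le|F|+2\tau s$. Both parts of $f(x)$ are nonnegative, so
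\begin{equation}\label{nearly}
\cost(x)-|F|\le2\tau s\qquad\text{and}\qquad\sum_{u}\dist(x|_{N(u)},P_u)^2\le6c\tau s.
\end{equation}
Using Lemma~\ref{local} at the checks that $w$ satisfies, and the trivial bound $r_u\le d_0$ at the others, we get
\[
\|r\|^2\le d_0^2\,(6cd\tau s+\tau^2s/d)\le7cd\,d_0^2\,\tau s.
\]
Lemma~\ref{sharp}, with \eqref{nearly} and \eqref{tau}, now yields
\[
(1-2\theta)|\omega|\le\big(2\tau+2Kd_0\sqrt{7cd\tau}\big)s\le(1-2\theta)s/4.
\]
Since $y'_v\ne w_v$ implies $\omega_v\ge1/2$, there are at most $2|\omega|\le s/2$ such $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $w$ be the transmitted codeword, and suppose there are initially at most $\gamma n$ errors. By Lemma~\ref{round}, with $s=|F|$, each round at least halves the number of errors. So we reach $w$ within $O(\log n)$ rounds. The decoder cannot stop earlier, since the minimum distance exceeds $\alpha n>\gamma n$.

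Up to relabeling there are only boundedly many possible polytopes $P_u$, and a round consists of boundedly many steps starting from a word. So all the vectors $x_v$ and $z^u$ that ever occur belong to a finite set of rational points that does not depend on $n$. Each local update is therefore a table lookup, and the assertion about parallel running time follows.

For the sequential running time, suppose that $y$ satisfies every check adjacent to $v$ and that $x$ agrees with $y$ on all neighbors of these checks. Then the next value of $x_v$ is the point of $\Delta$ nearest $(1+\tau)y_v$, which is $y_v$. By induction, after $i$ steps we have $x_v=y_v$ unless $v$ is within distance $2i-1$ in $G$ of a check violated by $y$. There are at most $c|F|$ violated checks. Given a list of them, we can thus carry out a round, and produce the list for the next round, in time $O(|F|)$. The first list takes time $O(n)$, and the values of $|F|$ in successive rounds sum to at most $2\gamma n$.
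\end{proof}

We record two consequences for expander codes. First, taking each $C_u$ to be the words of a prescribed parity and starting from $y=0$, we can recover any vector of weight at most $\gamma n$ from its syndrome in time $O(n)$. Second, this is stable under noise. If $j\le(\tau^2/d)\lfloor\gamma n\rfloor$ of the syndrome bits are wrong, then repeated use of Lemma~\ref{round} shows that after $O(\log n)$ rounds at most $\lceil dj/\tau^2\rceil$ errors remain.

\begin{proof}[Proof of Corollary~\ref{spectral}]
Here $c=2$ and $n=d|U|/2$. Choose $\lambda'$ with $\max\{\lambda,1\}<\lambda'<d_0$, and put $\alpha=(\lambda'-\lambda)/d^2$. By the Alon--Chung lemma \cite{AC}, any $W\subseteq U$ spans at most $\frac12|W|(\lambda+d|W|/|U|)$ edges. If $X$ is a set of at most $\alpha n$ edges and $W=N(X)$ is its set of endpoints, then $|W|\le\alpha d|U|$, so $|X|\le\lambda'|W|/2$. Thus the incidence graph is an $(\alpha,1/\lambda')$-expander, and Theorem~\ref{main} applies.
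\end{proof}

\section{Proof of Theorem~\ref{quantum}}\label{secQuantum}

Let $m=|U|=\Theta(n)$, and let $H\in\FF^{m\times n}$ be the biadjacency matrix of $G$. The quantum expander code of $G$ is its hypergraph product code \cite{TZ}, which has length $N=n^2+m^2$. Its two types of errors are corrected separately, and after a transposition they pose the same problem, as follows. An \emph{error} is a pair $(X,Y)\in\FF^{n\times n}\times\FF^{m\times m}$, and its \emph{weight} is its number of nonzero entries. Given the \emph{syndrome}
\[
\sigma=HX+YH,
\]
we must find a pair of the form $(X+ZH,\,Y+HZ)$ with $Z\in\FF^{n\times m}$.

The idea of reducing this to one classical decoding for each basis codeword is due to Quintavalle and Campbell \cite{QC}. What remains for us is to do the accompanying linear algebra in time $O(n^2)$.

\begin{lemma}\label{peel}
Given $I\subseteq V$ with $|I|\le\alpha n$, we can find in time $O(n^2)$ an $L\in\FF^{n\times m}$ such that $LHx=x$ for all $x$ supported on $I$, and such that each of $L$, $L^{\mathsf T}$ can be applied to a vector in time $O(n)$.
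\end{lemma}

\begin{proof}
Since $\delta>1/2$, for each nonempty $I'\subseteq I$ some check has exactly one neighbor in $I'$. So we can greedily order $I$ as $v_1,v_2,\dots$ and find checks $u_1,u_2,\dots$ with $u_i$ adjacent to $v_i$ and to no later $v_j$. The corresponding submatrix of $H$ is unitriangular and has $O(n)$ nonzero entries. Let $L$ be its inverse, padded with zeros. Both $L$ and $L^{\mathsf T}$ can be applied by substitution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quantum}]
We precompute a basis $\mathcal B$ of $\{g:Hg=0\}$, a basis $\mathcal B'$ of the space of row vectors $\{h:hH=0\}$, and an $R\in\FF^{n\times m}$ with $HRH=H$.

Suppose $(X,Y)$ has weight at most $t$, where $t=\Omega(n)$ is the smaller of the radii that Theorem~\ref{main} gives for $H$ and $H^{\mathsf T}$. In particular $t\le\alpha\min\{m,n\}$, and $\sigma$ has $O(n)$ nonzero entries, which we list. For $g\in\mathcal B$ and $h\in\mathcal B'$ we have
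\[
\sigma g=H(Xg)\qquad\text{and}\qquad h\sigma=(hY)H.
\]
The vectors $Xg$ and $hY$ have weight at most $t$, so each can be recovered in time $O(n)$ by syndrome decoding. Let $I$ be the union of the supports of the vectors $Xg$, and $J$ the union of the supports of the vectors $hY$. These index nonzero rows of $X$ and nonzero columns of $Y$ respectively, so each has size at most $t$.

Let $L$ be given by Lemma~\ref{peel} for $I$. The same lemma for $H^{\mathsf T}$ gives an $L'\in\FF^{n\times m}$ with $yHL'=y$ for all row vectors $y$ supported on $J$. Set $R'=L'+R+L'HR$. Then
\begin{equation}\label{inverse}
HR'H=H,\qquad\text{and}\qquad yHR'=y\ \text{ for all $y$ supported on $J$.}
\end{equation}
The decoder returns
\[
X'=L\sigma,\qquad Y'=(\mathrm{Id}+HL)\sigma R'.
\]
Each multiplication needed for $R'$, $X'$ and $Y'$ can be arranged to have $H$, $\sigma$, $L$ or $L'$ as its left factor, so the total time is $O(n^2)=O(N)$.

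\mn
It remains to check that the answer is correct. For $g\in\mathcal B$ we have $X'g=LHXg=Xg$, so $X+X'=Z_1H$ for some $Z_1$. For $h\in\mathcal B'$, \eqref{inverse} gives $hY'=h\sigma R'=hYHR'=hY$, so $Y+Y'=HZ_2$ for some $Z_2$.

Next, $(\mathrm{Id}+HL)\sigma g=HXg+HX'g=0$ for all $g\in\mathcal B$. So the rows of $(\mathrm{Id}+HL)\sigma$ lie in the row space of $H$, and \eqref{inverse} gives $Y'H=(\mathrm{Id}+HL)\sigma$. That is, $HX'+Y'H=\sigma$, whence $H(Z_1+Z_2)H=0$. Now $Z=Z_1+RH(Z_1+Z_2)$ satisfies $ZH=Z_1H$ and $HZ=HZ_2$, so $(X',Y')=(X+ZH,\,Y+HZ)$.
\end{proof}

\end{document}
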